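\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\f}{\infty}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Gaps of the spectrum in bases below the golden ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $\beta\in(1,2)$ let $0=x_0<x_1<x_2<\cdots$ be the sums of distinct nonnegative powers of $\beta$. Komornik conjectured that $x_{j+1}-x_j\to0$ for every non-Pisot base $\beta<\frac{1+\sqrt5}{2}$. In this paper we prove the conjecture, with a polynomial rate, for all bases outside a set of Hausdorff dimension zero. More precisely, we show that for $\beta<2^{89/128}\approx1.6192$ outside such a set, the Bernoulli convolution with ratio $1/\beta$ has a H\"older continuous density and satisfies a local limit theorem. Furthermore, below the golden ratio this density is positive in the interior of its support. The main tool is a coupling of binary words which comes from the Elias--Bassalygo bound in coding theory.
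\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Given $\beta\in(1,2)$, the \emph{spectrum} of $\beta$ is the set
\[
X_\beta:=\set{\sum_{i=0}^{n}d_i\beta^i:\ n\ge0,\ d_i\in\set{0,1}}.
\]
It meets each bounded interval in a finite set. So we can list its elements as $0=x_0<x_1<x_2<\cdots$, and define
\[
L(\beta):=\limsup_{j\to\f}\,(x_{j+1}-x_j).
\]
Erd\H{o}s, Jo\'o and Komornik \cite{EJK90} proved that all gaps $x_{j+1}-x_j$ are at most $1$, and that $L(\beta)=1$ for $\beta\ge\beta_G:=\frac{1+\sqrt5}{2}$. They asked for which bases $L(\beta)$ vanishes (see also \cite{EJK98}). It is known that $L(\beta)>0$ for Pisot numbers (cf.~\cite{EK98}), and Komornik \cite{Ko02} conjectured that there is no other obstruction:
\begin{equation}\label{eq:conj}
L(\beta)=0\quad\textrm{for every non-Pisot number }\beta\in(1,\beta_G).
\end{equation}
Erd\H{o}s and Komornik \cite{EK98} proved $L(\beta)=0$ for $\beta\le2^{1/4}$ with one possible exception, and Akiyama and Komornik \cite{AK13} proved it for all $\beta\le2^{1/3}$. Feng \cite{Fe16} showed that $L(\beta)=0$ if $\beta<\sqrt2$ and $\beta^2$ is not a Pisot number. To our knowledge this is the widest range in the literature.

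The number $\sqrt2$ also appears in the theory of Bernoulli convolutions. For a finite or infinite sequence $u=(u_i)$ of zeros and ones we write $\Pi(u):=\sum_{i\ge1}u_i\beta^{-i}$. Let $\mu_k$ be the law of $\Pi(u)$ for a uniformly chosen $u\in\set{0,1}^k$. Then $\mu_k$ converges weakly to the \emph{Bernoulli convolution} $\mu=\mu_\f$, whose support is
\[
I:=[0,b],\qquad b:=\frac1{\beta-1}.
\]
Solomyak \cite{So95} proved that $\mu$ has an $L^2$ density for almost every $\beta\in(1,2)$. Building on the work of Hochman \cite{Ho14}, Shmerkin \cite{Sh14,Sh19} showed that outside a set of Hausdorff dimension zero, $\mu$ has a density which lies in $L^p$ for all $p<\f$, and which is continuous if $\beta<\sqrt2$. Recently, Cheng, Fang, Ma and Zhang \cite{CFMZ} obtained the $L^p$ statement for every rational base, and Kittle and Kogler \cite{KK} found explicit algebraic bases close to $1$ with a continuous density.

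To state our main result we need two conditions on $\beta$. Let $\|x\|$ be the distance from $x$ to $\Z$.
\begin{enumerate}
\item[(ES)] There exists $R>0$ such that, for infinitely many $n$, every nonzero $(c_i)\in\set{-1,0,1}^n$ satisfies $|\sum_{i=1}^nc_i\beta^{-i}|\ge\beta^{-Rn}$.
\item[(EK)] For each $h\in\N$ there exist $c>0$ and $n_0\in\N$ such that
\[
\sum_{j=0}^{n-1}\|t\beta^{hj}\|^2\ge cn\qquad\forall\, t\in[1,\beta^h],\ n\ge n_0.
\]
\end{enumerate}
Let $\mathcal E$ be the set of $\beta\in(1,2)$ for which (ES) or (EK) fails. The exponential separation condition (ES) holds outside a set of Hausdorff dimension zero by \cite{Ho14} (see \cite[Definition 1.4]{Sh19} and the paragraph after it). For each fixed $h$, the same is true for the inequality in (EK) by the argument of Erd\H{o}s \cite{Er40} and Kahane \cite{Ka71} (see \cite[Section 6]{PSS} and \cite[Section 2]{Sh14}). Therefore,
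\[
\dim_H\mathcal E=0.
\]

\begin{theorem}\label{th:main}
Let $\beta\in(1,\beta_G)\setminus\mathcal E$.
\begin{enumerate}[{\rm(i)}]
\item There exist $C,\ga>0$ such that $x_{j+1}-x_j\le Cx_j^{-\ga}$ for all $j\ge1$. In particular, $L(\beta)=0$.
\item $L(\beta')\to0$ as $\beta'\to\beta$.
\end{enumerate}
Consequently, the set $\set{\beta\in(1,\beta_G):L(\beta)>0}$ is meagre and has Hausdorff dimension zero.
\end{theorem}

We will deduce Theorem \ref{th:main} from the following result. Let
\[
\beta_*:=2^{89/128}\approx1.6192,\quad\textrm{so that}\quad \beta_*>\beta_G\approx1.6180.
\]

\begin{theorem}\label{th:density}
Let $\beta\in(1,\beta_*)\setminus\mathcal E$.
\begin{enumerate}[{\rm(i)}]
\item The measure $\mu$ has a H\"older continuous density $f$ on $\R$.
\item There exist $C,\ga>0$ such that for every $N\in\N$ and every interval $J$,
\[
|\mu_N(J)-\mu(J)|\le C\beta^{-\ga N}\big(|J|+\beta^{-N}\big).
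\]
\item If $\beta<\beta_G$, then $f(x)>0$ for all $x\in(0,b)$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:1}\mbox{}
\begin{enumerate}[{\rm(i)}]
\item Theorem \ref{th:main} falls short of the full conjecture (\ref{eq:conj}). We do not know how to verify (EK) for a given base, so the theorem does not decide, for example, whether $L(8/5)=0$.
\item The bound $\beta_G$ is optimal in Theorem \ref{th:main} by \cite{EJK90}. It is also optimal in Theorem \ref{th:density} (iii). Indeed, if $\beta>\beta_G$ and $x=1/(\beta^2-1)$, then (\ref{eq:refinement}) below gives $f(x)=(\beta/2)^2f(x)$, and thus $f(x)=0$.
\end{enumerate}
\end{remark}

The results of Feng and Shmerkin for $\beta<\sqrt2$ are proved by splitting the digits into those in even and those in odd positions. Each half must have entropy larger than $\log\beta$ per digit of the whole word, which forces $\beta<\sqrt2$. The main difficulty is to avoid this loss. We will show that inside \emph{every} interval of length $\beta^{-k}$, the atoms of $\mu_k$ cannot concentrate at a slightly smaller scale (see Proposition \ref{prop:key}). Our strategy is to compare two words $u,v$, which are obtained from a common random word by independently changing a proportion $\rho$ of its digits. This is the device behind the Elias--Bassalygo bound \cite{Ba65}. The changes spread out the difference $\Pi(u)-\Pi(v)$, while the digits on which $u$ and $v$ agree spread out their common position. These two steps require
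\[
H(\rho):=-\rho\log\rho-(1-\rho)\log(1-\rho)>\log\beta\quad\textrm{and}\quad\big(1-2\rho(1-\rho)\big)\log2>\log\beta,
\]
respectively. For $\rho=3/16$ we have $2\rho(1-\rho)=39/128$, and
\begin{equation}\label{eq:numerics}
H\Big(\frac3{16}\Big)=0.48257\ldots>\frac{89}{128}\log2=0.48195\ldots>\log\beta_G=0.48121\ldots.
\end{equation}
So the method just covers the whole range of (\ref{eq:conj}).

The paper is arranged in the following way. In Section \ref{s2} we deduce from Shmerkin's theorem on $L^p$ dimensions a uniform upper bound for sums with restricted digits. In Section \ref{s3} we combine it with (EK) to get Fourier estimates. The coupling argument is given in Section \ref{s4}. Then in Section \ref{s5} we prove Theorem \ref{th:density} (i)--(ii). Finally, in Section \ref{s6} we prove Theorem \ref{th:density} (iii) and Theorem \ref{th:main}.

\section{Upper bounds for sums with restricted digits}\label{s2}

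In this section we only assume that $\beta\in(1,2)$ satisfies (ES). For $m\in\N$ let
\[
\mathcal W_m:=\set{W\subset\set{0,1}^m:\ \#W\ge\beta^m}.
\]
For $\W=(W_1,\ldots,W_K)\in\mathcal W_m^K$ we view $W_1\times\cdots\times W_K$ as a set of words of length $mK$, and we denote by $\mu_\W$ the law of $\Pi(u)$ for a uniformly chosen $u$ in this set.

\begin{proposition}\label{prop:frostman}
For any $m\in\N$ and $\ep>0$ there exists $C>0$ such that
\[
\mu_\W(J)\le C\beta^{-(1-\ep)mK}
\]
for all $K\in\N$, all $\W\in\mathcal W_m^K$ and all intervals $J$ with $|J|\le\beta^{-mK}$.
\end{proposition}

The point is that the sequence $\W$ is arbitrary. When it is generated by a uniquely ergodic system, the bound is due to Shmerkin.

\begin{lemma}[{\cite[Theorem 1.11]{Sh19}}]\label{lem:shmerkin}
Let $T$ be a uniquely ergodic homeomorphism of a compact metric space $Y$, and let $W:Y\to\mathcal W_m$ be continuous. For $y\in Y$ let $\eta_y$ be the law of $\Pi(u^{(1)}u^{(2)}\ldots)$, where the blocks $u^{(j)}$ are independent and uniform in $W(T^{j-1}y)$. Then for each $\delta>0$ there exists $r_0>0$ such that
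\[
\eta_y(J)\le|J|^{1-\delta}\quad\textrm{for all }y\in Y\textrm{ and all intervals $J$ with }|J|\le r_0.
\]
\end{lemma}

\begin{proof}
We check the hypotheses of the cited theorem. The measures $\eta_y$ are generated by the model with ratio $\beta^{-m}$ whose digit law at $y$ is uniform on $\Pi(W(y))$. By (ES) the map $\Pi$ is injective on words of a given length, and the model has exponential separation. Each $\eta_y$ is an infinite convolution of measures whose atoms have mass at most $1/2$, so it has no atoms by L\'evy's theorem. Moreover, $\eta_y$ and the digit law depend continuously on $y$. Thus the model is pleasant in the sense of \cite{Sh19}.

Let $\PP$ be the invariant measure, and let $\mathcal D_n$ be the family of dyadic intervals of length $2^{-n}$. The cited theorem says that for each $p>1$,
\[
\lim_{n\to\f}\frac{-\log_2\sum_{Q\in\mathcal D_n}\eta_y(Q)^p}{(p-1)n}=\min\set{1,\frac{\int\log\#W\,d\PP}{m\log\beta}}=1
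\]
uniformly in $y$. The lemma follows by keeping one term of the sum and taking $p>2/\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:frostman}]
For $\W=(W_j)\in\mathcal W_m^\Z$ let $p_K(\W)$ be the largest mass which $\mu_{(W_1,\ldots,W_K)}$ gives to a closed interval of length $b\beta^{-mK}$. Since $b>1$, it suffices to prove that
\begin{equation}\label{eq:growth}
\limsup_{K\to\f}\frac1K\max_\W\log p_K(\W)\le-m\log\beta.
\end{equation}

First we note two properties of $p_K$. Let $u,v$ be words of lengths $mK,mK'$. Then $\Pi(uv)=\Pi(u)+\beta^{-mK}\Pi(v)$ and $0\le\Pi(v)\le b(1-\beta^{-mK'})$. So, if $\Pi(uv)$ lies in a given interval of length $b\beta^{-m(K+K')}$, then $\Pi(u)$ lies in a fixed interval of length $b\beta^{-mK}$; and for each $u$ the value $\Pi(v)$ lies in an interval of length $b\beta^{-mK'}$. This gives
\begin{equation}\label{eq:submult}
p_{K+K'}(\W)\le p_K(\W)\,p_{K'}(\sigma^K\W),
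\end{equation}
where $\sigma$ is the left shift. Furthermore, let $\tilde p$ be defined as $p_K(\W)$, but with the $j$-th block left out of the sum. Then $2^{-m}\tilde p\le p_K(\W)\le\tilde p$ for any choice of $W_j$. Hence,
\begin{equation}\label{eq:lipschitz}
\textrm{changing one entry of $\W$ changes $\log p_K(\W)$ by at most $m\log2$.}
\end{equation}

By (\ref{eq:submult}) the continuous functions $\log p_K$ form a subadditive sequence. So by \cite{Sc98} the left side of (\ref{eq:growth}) equals the supremum of $\lim_K\frac1K\int\log p_K\,d\nu$ over all ergodic shift-invariant measures $\nu$ on $\mathcal W_m^\Z$. Fix such a $\nu$, and take $\delta>0$. By the Jewett--Krieger theorem \cite{Je70,Kr72}, the system $(\mathcal W_m^\Z,\nu,\sigma)$ is measurably isomorphic to a uniquely ergodic homeomorphism $T$ of a compact totally disconnected metric space $Y$. Under this isomorphism the coordinate $W_1$ becomes a measurable function from $Y$ to $\mathcal W_m$. It agrees with some continuous function $W:Y\to\mathcal W_m$ outside a set of measure at most $\delta$. Write $\W(y):=(W(T^{j-1}y))_{j\in\Z}$. Then by (\ref{eq:lipschitz}) it follows that
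\[
\int\log p_K\,d\nu\le\max_{y\in Y}\log p_K(\W(y))+\delta Km\log2.
\]
If the sum over the first $K$ blocks lies in $J$, then the infinite sum lies in $J+\beta^{-mK}I$. So Lemma \ref{lem:shmerkin} gives $p_K(\W(y))\le(2b\beta^{-mK})^{1-\delta}$ for all $y$ and all large $K$. Dividing by $K$, and letting $K\to\f$ and then $\delta\to0$, we obtain (\ref{eq:growth}).
\end{proof}

\section{Fourier estimates beyond the last digit}\label{s3}

From now on we fix $\beta\in(1,\beta_*)\setminus\mathcal E$ and an integer $h\ge2$ satisfying
\begin{equation}\label{eq:h}
\Big(1-\frac1h\Big)\frac{89}{128}\log2>\log\beta.
\end{equation}
We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on $\beta$, on parameters such as $h,m,\ep$, and on the test functions of Section \ref{s5}, but not on the length of the words or on the scales and intervals considered. Let $\hat\nu(\xi):=\int e^{-2\pi i\xi x}\,d\nu(x)$.

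In this section we will estimate Fourier transforms at frequencies somewhat larger than $\beta^k$, where $k$ is the number of digits. As in \cite{Sh14}, we reserve a sparse set of digits to produce decay. Call a position \emph{reserved} if it is divisible by $h$. For $k\in h\N$ let $\tau_k$ be the law of $\sum_{j=1}^{k/h}d_j\beta^{-hj}$, where the digits $d_j\in\set{0,1}$ are independent and uniform.

\begin{proposition}\label{prop:fourier}
There exists $a\in(0,1]$, depending only on $\beta$ and $h$, with the following property. Let $m\in h\N$ and $\ep>0$. Suppose that $\W\in\mathcal W_m^K$, and that every word in every $W_j$ vanishes at the reserved positions. Put $k=mK$ and $\nu=\mu_\W*\tau_k$. Then, uniformly in $K$ and $\W$,
\[
\int_{|\xi|\le\beta^k}|\hat\nu(\xi)|^2\,d\xi\lesssim\beta^{\ep k}\qquad\textrm{and}\qquad\int_{\beta^k\le|\xi|\le\beta^{(1+a)k}}|\hat\nu(\xi)|^2\,d\xi\lesssim\beta^{-ak}.
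\]
\end{proposition}

We need two standard inequalities.

\begin{lemma}\label{lem:fejer}
For any probability measure $\nu$ on $\R$, any $R>0$ and any $\xi_0\in\R$ we have
\begin{align}
\int_{|\xi-\xi_0|\le R}|\hat\nu(\xi)|^2\,d\xi&\le5R\sup_{|J|=1/R}\nu(J),\label{eq:fejer-1}\\
(\nu\times\nu)\set{(x,y):|x-y|\le1/R}&\le\frac5R\int_{|\xi|\le R}|\hat\nu(\xi)|^2\,d\xi.\label{eq:fejer-2}
\end{align}
\end{lemma}

\begin{proof}
The function $F(x)=\big(\frac{\sin(\pi x/2)}{\pi x/2}\big)^2$ is at least $4/\pi^2$ on $[-1,1]$, and $\hat F(\xi)=2\max\set{1-2|\xi|,0}$. Then (\ref{eq:fejer-1}) and (\ref{eq:fejer-2}) follow respectively from
\begin{align*}
\int F\Big(\frac{\xi-\xi_0}R\Big)|\hat\nu(\xi)|^2\,d\xi&\le R\iint\hat F(R(x-y))\,d\nu(x)\,d\nu(y),\\
\iint F(R(x-y))\,d\nu(x)\,d\nu(y)&=\frac1R\int\hat F\Big(\frac\xi R\Big)|\hat\nu(\xi)|^2\,d\xi.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fourier}]
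By Proposition \ref{prop:frostman} and (\ref{eq:fejer-1}) we have
\begin{equation}\label{eq:window}
\int_{|\xi-\xi_0|\le\beta^k}|\hat\mu_\W(\xi)|^2\,d\xi\lesssim\beta^{\ep k}\qquad\forall\,\xi_0\in\R.
\end{equation}
Since $|\hat\tau_k|\le1$, this proves the first inequality.

Next we prove the second one, where we may assume that $k$ is large. Let $c$ be given by (EK) for our $h$, and put
\[
a:=\min\set{1,\ c,\ \frac c{2h\log\beta}},\qquad\theta:=\beta^h,\qquad n:=k/h.
\]
If $\beta^k\le|\xi|\le\beta^{(1+a)k}$, then $|\xi|=t\theta^{n+j_0}$ with $t\in[1,\theta)$ and an integer $j_0\in[0,an]$. So by (EK),
\[
\sum_{j=1}^n\|\xi\theta^{-j}\|^2=\sum_{j=j_0}^{j_0+n-1}\|t\theta^j\|^2\ge cn-\frac{j_0}4\ge\frac{cn}2.
\]
Using $|\cos\pi x|\le e^{-2\|x\|^2}$ we obtain
\[
|\hat\tau_k(\xi)|=\prod_{j=1}^n|\cos(\pi\xi\theta^{-j})|\le e^{-cn}\le\beta^{-2ak}.
\]
The range of $\xi$ is covered by $O(\beta^{ak})$ intervals of length $2\beta^k$. By (\ref{eq:window}) with $\ep=a$, each of them contributes $O(\beta^{ak}\beta^{-4ak})$ to the integral. This gives the second inequality.
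\end{proof}

\section{Distribution of finite sums inside a short interval}\label{s4}

In this section we will prove the following estimate. Note that, up to the factor $\beta^{\ep k}$, it is the bound which Lebesgue measure would give.

\begin{proposition}[Key proposition]\label{prop:key}
For each $\ep>0$ there exists $m\in\N$ with the following property. Let $k\in m\N$ and $0\le s\le ak$. Let $(Q_i)$ be disjoint intervals of length at most $\beta^{-k-s}$, all contained in an interval $J$ of length $(b+1)\beta^{-k}$. Then
\[
\sum_i\mu_k(Q_i)^2\lesssim\beta^{\ep k-2k-s}.
\]
\end{proposition}

The usual Elias--Bassalygo argument controls the Hamming distance of two words on average. We need to control it in most blocks at the same time. This is done by the following lemma, which is a variant of Talagrand's positivity principle (cf.~\cite{Pa07}); like that principle, it is proved by a random perturbation of the measure.

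\begin{lemma}\label{lem:positivity}
Let $\eta\in(0,1)$. Let $(z_1,\ldots,z_K)$ and $(z_1',\ldots,z_K')$ be two independent random $K$-tuples of vectors in the unit ball of $\R^\ell$, with the same finitely supported law. Then with probability at least $\frac12e^{-2K/\eta^3}$ we have
\[
\#\set{j:\langle z_j,z_j'\rangle<-\eta}\le\eta K.
\]
\end{lemma}

\begin{proof}
Write $t_j=\langle z_j,z_j'\rangle\in[-1,1]$ and $\Lambda=2/\eta^3$. For all integers $n_j\ge0$,
\[
\EE\prod_jt_j^{n_j}=\Big|\EE\bigotimes_jz_j^{\otimes n_j}\Big|^2\ge0.
\]
So $Z(\lambda):=\EE\exp(\sum_j\lambda_jt_j)$ is a power series with nonnegative coefficients and constant term $1$. For $\lambda\in[0,\Lambda]^K$ let $\PP_\lambda$ be the probability measure with density $\exp(\sum_j\lambda_jt_j)/Z(\lambda)$. Then $Z(\lambda)\ge1$, and
\[
\EE_\lambda t_j=\partial_j\log Z(\lambda)\in[0,1],\qquad\Var_\lambda t_j=\partial_j^2\log Z(\lambda).
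\]
Hence $\int_0^\Lambda\Var_\lambda t_j\,d\lambda_j\le1$ for any values of the other coordinates. By averaging over the cube we can find $\lambda$ with $\sum_j\Var_\lambda t_j\le K/\Lambda$.

Since $\EE_\lambda t_j\ge0$, Chebyshev's inequality shows that the $\PP_\lambda$-expected number of indices with $t_j<-\eta$ is at most $K/(\Lambda\eta^2)=\eta K/2$. So the required event has $\PP_\lambda$-probability at least $1/2$. The density of $\PP_\lambda$ is at most $e^{\Lambda K}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By (\ref{eq:h}) we can choose $\eta\in(0,1)$ such that
\begin{equation}\label{eq:eta}
\Big(1-\frac1h\Big)\Big(\frac{89}{128}-2\eta\Big)\log2\ge\log\beta\quad\textrm{and}\quad2^\eta\le\beta^{\ep/4}.
\end{equation}
Next we choose $m\in16h\N$, and put $\ell:=m(1-1/h)\in16\N$. Note that $\binom\ell{3\ell/16}\ge e^{H(3/16)\ell}/(\ell+1)$. So by (\ref{eq:numerics}) and (\ref{eq:h}) we can take $m$ so large that
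\begin{equation}\label{eq:m}
\binom\ell{3\ell/16}\ge\beta^m\quad\textrm{and}\quad e^{2/\eta^3}\le\beta^{\ep m/4}.
\end{equation}
Write $k=mK$, and cut the words of length $k$ into $K$ blocks of length $m$. Each block has $\ell$ unreserved positions. Let $S\subset\set{0,1}^m$ be the set of words with exactly $3\ell/16$ ones in the unreserved positions, and with arbitrary digits in the reserved positions. Choose $w\in\set{0,1}^k$ and $e,e'\in S^K$ independently and uniformly, and put
\[
u:=w\oplus e,\qquad v:=w\oplus e',
\]
where $\oplus$ is digitwise addition modulo $2$. Then $u$ is uniform in $\set{0,1}^k$ and independent of $(e,e')$. Moreover, given $w$, the words $u$ and $v$ are independent and have the same law.

Call a block \emph{good} if $e$ and $e'$ differ in at most $(\frac{39}{128}+2\eta)\ell$ of its unreserved positions. Let $G$ be the event that all but at most $\eta K$ blocks are good, and let $A$ be the event $|\Pi(u)-\Pi(v)|\le\beta^{-k-s}$. We will estimate the probability of $G\cap A\cap\set{\Pi(u)\in J}$ from both sides, in three steps.

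\medskip
Step I. We prove that
\begin{equation}\label{eq:step1}
\sum_i\mu_k(Q_i)^2\le2\beta^{\ep k/4}\,\PP\big(G\cap A\cap\set{\Pi(u)\in J}\big).
\end{equation}
Let $z_j\in\R^\ell$ be the vector with coordinates $(e_p-\frac3{16})/\sqrt\ell$, where $p$ runs over the unreserved positions of the $j$-th block. Define $z_j'$ in the same way from $e'$. Then $|z_j|^2=|z_j'|^2=39/256$, and the proportion of these positions at which $e,e'$ differ equals
\[
|z_j-z_j'|^2=\frac{39}{128}-2\langle z_j,z_j'\rangle.
\]
So the $j$-th block is good whenever $\langle z_j,z_j'\rangle\ge-\eta$.

Fix $i$. Conditioned on $w$ and on the event $\Pi(u),\Pi(v)\in Q_i$, the words $e,e'$ are still independent and have the same law. Thus, by Lemma \ref{lem:positivity} and (\ref{eq:m}), the conditional probability of $G$ is at least $\frac12\beta^{-\ep k/4}$. By the Cauchy--Schwarz inequality it follows that
\[
\PP\big(G\cap\set{\Pi(u),\Pi(v)\in Q_i}\big)\ge\frac12\beta^{-\ep k/4}\,\EE\Big[\PP(\Pi(u)\in Q_i\mid w)^2\Big]\ge\frac12\beta^{-\ep k/4}\mu_k(Q_i)^2.
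\]
The events on the left are disjoint for different $i$, and they are contained in $G\cap A\cap\set{\Pi(u)\in J}$. This proves (\ref{eq:step1}).

\medskip
Step II. We prove that
\begin{equation}\label{eq:step2}
\PP\big(G\cap A\cap\set{\Pi(u)\in J}\big)\lesssim\beta^{-k+\ep k/2}\,\PP(A).
\end{equation}
Let $D:=\set{p:e_p\ne e_p'}$. Then
\[
\Pi(u)-\Pi(v)=\sum_{p\in D}(2u_p-1)\beta^{-p}.
\]
So both $G$ and $A$ are determined by $e$, $e'$ and $(u_p)_{p\in D}$. Condition on these data, and suppose that $G$ holds. The remaining digits of $u$ are independent and uniform. Hence $u$ is uniform in a product $V_1\times\cdots\times V_K$, where $V_j$ consists of the words of length $m$ with the prescribed digits in $D$.

A good block has at least $(\frac{89}{128}-2\eta)\ell$ positions outside $D$, and then $V_j\in\mathcal W_m$ by (\ref{eq:eta}). Put $W_j=V_j$ for the good blocks, and $W_j=\set{0,1}^m$ for the others. Then $\W=(W_1,\ldots,W_K)\in\mathcal W_m^K$, and $\prod_j\#W_j\le2^{\eta k}\prod_j\#V_j$. So by (\ref{eq:eta}) and Proposition \ref{prop:frostman}, the conditional probability of $\Pi(u)\in J$ is at most
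\[
2^{\eta k}\mu_\W(J)\lesssim\beta^{\ep k/4}\beta^{-(1-\ep/4)k}.
\]
Averaging over $G\cap A$ gives (\ref{eq:step2}).

\medskip
Step III. We prove that
\begin{equation}\label{eq:step3}
\PP(A)\lesssim\beta^{-k-s+\ep k/4}.
\end{equation}
Condition on $w$. Then the reserved digits of $u$ are independent and uniform, and they are independent of the unreserved digits. The latter are independent from block to block, and in each block they are uniform in a Hamming sphere with $\binom\ell{3\ell/16}$ elements. So by (\ref{eq:m}) the conditional law of $\Pi(u)$ is a measure $\nu_w=\mu_\W*\tau_k$ of the form considered in Proposition \ref{prop:fourier}. Since $s\le ak$, by (\ref{eq:fejer-2}) and that proposition it follows that
\[
\PP(A\mid w)\le5\beta^{-k-s}\int_{|\xi|\le\beta^{k+s}}|\hat\nu_w(\xi)|^2\,d\xi\lesssim\beta^{-k-s+\ep k/4}
\]
uniformly in $w$. This proves (\ref{eq:step3}).

\medskip
The proposition follows by combining (\ref{eq:step1}), (\ref{eq:step2}) and (\ref{eq:step3}).
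\end{proof}

\section{Continuity of the density}\label{s5}

In this section we will prove Theorem \ref{th:density} (i)--(ii). For a function $\psi$ and $s\ge0$ we write $\psi_s(x):=\beta^s\psi(\beta^sx)$. By a \emph{test function} we mean a smooth real function $\psi$ supported in $[0,1]$ with $\int\psi=0$. Put
\[
\ga:=a^2/64.
\]

\begin{proposition}\label{prop:uniform}
Let $\psi$ be a test function. Then for all $M\in\N$ and $N\in\N\cup\set\f$ with $N\ge(1-\ga)M$ we have
\[
\|\mu_N*\psi_M\|_\f\lesssim\beta^{-\ga M}.
\]
\end{proposition}

First we prove an $L^2$ estimate, and then we upgrade it by using Proposition \ref{prop:key}.

\begin{lemma}\label{lem:L2}
Let $\psi$ be a test function. If $n\in h\N$ and $(1+a/4)n\le s\le(1+a/2)n$, then
\[
\|\mu_n*\psi_s\|_2^2\lesssim\beta^{-an/4}.
\]
\end{lemma}

\begin{proof}
By (\ref{eq:h}) we have $2^{h-1}\ge\beta^h$. So Proposition \ref{prop:fourier} applies to $\mu_n$, with $m=h$ and $W_j=\set{0,1}^{h-1}\times\set0$. We split the integral
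\[
\|\mu_n*\psi_s\|_2^2=\int|\hat\mu_n(\xi)|^2|\hat\psi(\beta^{-s}\xi)|^2\,d\xi
\]
into three parts.
\begin{itemize}
\item If $|\xi|\le\beta^n$, then $\hat\psi(0)=0$ gives $|\hat\psi(\beta^{-s}\xi)|^2\lesssim\beta^{2(n-s)}\le\beta^{-an/2}$. By Proposition \ref{prop:fourier} with $\ep=a/4$, this part is $O(\beta^{-an/4})$.
\item The part with $\beta^n\le|\xi|\le\beta^{(1+a)n}$ is $O(\beta^{-an})$ by Proposition \ref{prop:fourier}.
\item The remaining part is at most $\beta^{2n}\int_{|\zeta|\ge\beta^{an/2}}|\hat\psi(\zeta)|^2\,d\zeta$. This is $O(\beta^{-an})$, since $\hat\psi$ decays faster than any power.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniform}]
We may assume that $M$ is large. Let $m$ be given by Proposition \ref{prop:key} for $\ep=a^2/16$. Let $k$ be the least multiple of $m$ with $(1+a)k\ge M$, and put $s:=M-k$. Then $k\ge M/2$ and $ak-2m\le s\le ak$. Let $n$ be the largest multiple of $h$ with $(1+a/4)n\le s$. Since $M$ is large, we have $s\le(1+a/2)n$ and $n\ge ak/2$. In particular,
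\[
k+n\le M-\frac{an}4\le\Big(1-\frac{a^2}{16}\Big)M\le N.
\]
So $\mu_N$ is the convolution of $\mu_{k+n}$ with a probability measure, and it suffices to estimate $\mu_{k+n}*\psi_M$.

Put $g:=\mu_n*\psi_s$. Then $g$ is supported in $[0,b+1]$, and for any $x\in\R$,
\begin{equation}\label{eq:pairing}
\mu_{k+n}*\psi_M(x)=\beta^k\int g\big(\beta^k(x-y)\big)\,d\mu_k(y).
\end{equation}
Partition $[0,b+1]$ into intervals $P_i$ of a common length $\delta\in[\beta^{-s}/2,\beta^{-s}]$. Note that
\[
\sup_{P_i}|g|^2\le\frac2\delta\int_{P_i}|g|^2+2\delta\int_{P_i}|g'|^2,\qquad g'=\beta^s\mu_n*(\psi')_s.
\]
Since $\psi'$ is also a test function, Lemma \ref{lem:L2} gives
\[
\sum_i\sup_{P_i}|g|^2\lesssim\beta^{s-an/4}.
\]
The intervals $Q_i:=x-\beta^{-k}P_i$ satisfy the hypotheses of Proposition \ref{prop:key}. Therefore, by (\ref{eq:pairing}) and the Cauchy--Schwarz inequality we conclude that
\begin{align*}
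|\mu_{k+n}*\psi_M(x)|&\le\beta^k\Big(\sum_i\mu_k(Q_i)^2\Big)^{1/2}\Big(\sum_i\sup_{P_i}|g|^2\Big)^{1/2}\\
&\lesssim\beta^{\ep k/2-an/8}\le\beta^{-a^2k/32}\le\beta^{-\ga M}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:density} (i)--(ii)]
Fix a smooth function $\phi\ge0$ supported in $[0,1]$ with $\int\phi=1$. Then $\psi:=\phi_1-\phi$ and $\phi'$ are test functions, and $\phi_{M+1}-\phi_M=\psi_M$.

First we prove (i). By Proposition \ref{prop:uniform} the functions $\mu*\phi_M$ converge uniformly as $M\to\f$. Their limit $f$ is a continuous density of $\mu$, and
\begin{equation}\label{eq:approx}
\|\mu*\phi_M-f\|_\f\lesssim\beta^{-\ga M}.
\end{equation}
Furthermore, $\|(\mu*\phi_M)'\|_\f=\beta^M\|\mu*(\phi')_M\|_\f\lesssim\beta^{(1-\ga)M}$. Hence
\[
|f(x)-f(y)|\lesssim\beta^{-\ga M}+\beta^{(1-\ga)M}|x-y|\qquad\forall\,M\in\N.
\]
Choosing $\beta^{-M}$ comparable to $|x-y|$ shows that $f$ is H\"older continuous with exponent $\ga$.

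Next we prove (ii). The measure $\mu$ is the convolution of $\mu_N$ with a probability measure on $\beta^{-N}I$. So by Proposition \ref{prop:uniform},
\[
\|\mu_N*\phi_N-\mu*\phi_N\|_\f\le b\beta^{-N}\|(\mu_N*\phi_N)'\|_\f=b\|\mu_N*(\phi')_N\|_\f\lesssim\beta^{-\ga N}.
\]
Put $M:=\lfloor(1+\ga)N\rfloor$. Then $N\ge(1-\ga)j$ for all $j\le M$, and thus
\[
\|\mu_N*\phi_M-\mu_N*\phi_N\|_\f\le\sum_{j=N}^{M-1}\|\mu_N*\psi_j\|_\f\lesssim\beta^{-\ga N}.
\]
Together with (\ref{eq:approx}) these estimates give
\[
\|\mu_N*\phi_M-f\|_\f\lesssim\beta^{-\ga N}.
\]
Let $J$ have endpoints $x\le y$. Since $\phi_M$ is a probability density on $[0,\beta^{-M}]$, we have
\[
\int_{x+\beta^{-M}}^{y}\mu_N*\phi_M\le\mu_N(J)\le\int_x^{y+\beta^{-M}}\mu_N*\phi_M.
\]
As $f$ is bounded, it follows that $|\mu_N(J)-\mu(J)|\lesssim\beta^{-\ga N}|J|+\beta^{-M}$. This proves (ii).
\end{proof}

\section{Positivity of the density and gaps of the spectrum}\label{s6}

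In this section we will prove Theorem \ref{th:density} (iii) and Theorem \ref{th:main}. Put $T_d(x):=\beta x-d$ for $d\in\set{0,1}$. By the self-similarity of $\mu$ and the continuity of $f$ we have
\begin{equation}\label{eq:refinement}
f(x)=\frac\beta2\big(f(T_0x)+f(T_1x)\big)\qquad\forall\,x\in\R.
\end{equation}

In the following we assume $\beta<\beta_G$, which is equivalent to $b/\beta>1$. Fix $\kappa\in(0,1/\beta)$ so small that
\[
1+\kappa\le\frac{b-\kappa}\beta\quad\textrm{and}\quad b-2\kappa>1,
\]
and put $B:=[\kappa,b-\kappa]$. Then $[1/\beta,1]$ lies in the interior of $B$, and $|B|>1$. A sequence $u\in\set{0,1}^\N$ with $\Pi(u)=x$ is called an \emph{expansion} of $x$. The next lemma is well known (cf.~\cite{EJK90,FS11}), and we include the short proof.

\begin{lemma}\label{lem:branching}\mbox{}
\begin{enumerate}[{\rm(i)}]
\item Each $x\in(0,b)$ is mapped into $B$ by an iterate of $T_0$ or of $T_1$.
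\item There exists $n_1\in\N$ such that for all $x\in B$ and $n\in\N$, the expansions of $x$ have at least $2^{\lfloor n/n_1\rfloor}$ different prefixes of length $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B':=[\frac{1+\kappa}\beta,\frac{b-\kappa}\beta]\subset B$. Then $T_0(B')\cup T_1(B')\subset B$. If $x>0$ lies to the left of $B'$, then its iterates under $T_0$ increase, and the first of them which is not to the left of $B'$ is less than $1+\kappa$. So it lies in $B'$. The reflection $x\mapsto b-x$ preserves $B$ and $B'$, and it interchanges $T_0$ and $T_1$. Thus each $x<b$ to the right of $B'$ reaches $B'$ under $T_1$. This proves (i).

If $x\in B$, then these iterates stay in $B$, and they reach $B'$ in fewer than $n_1$ steps for some fixed $n_1$. In $B'$ both maps can be applied without leaving $B$. Since the digits along any infinite orbit in $B$ form an expansion of its starting point, (ii) follows.
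\end{proof}

We also recall a theorem of Jordan and Rapaport, in the case which we need.

\begin{lemma}[{\cite[Theorem 1.1]{JR21}}]\label{lem:JR}
Suppose that $\beta$ satisfies {\rm(ES)}. If $\nu$ is an ergodic shift-invariant probability measure on $\set{0,1}^\N$ with entropy $h(\nu)$, then its image under $\Pi$ has Hausdorff dimension $\min\set{1,h(\nu)/\log\beta}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:density} (iii)]
Let $Z:=\set{x\in I:f(x)=0}$ and $\alpha:=\dim_HZ$. Suppose on the contrary that $Z$ meets $(0,b)$. By (\ref{eq:refinement}), $f(x)=0$ implies $f(T_0x)=f(T_1x)=0$. So $\Sigma:=\Pi^{-1}(Z)$ is a closed shift-invariant subset of $\set{0,1}^\N$.

First we prove $\alpha<1$. Take an open interval $U\subset I$ on which $f>0$. By (\ref{eq:refinement}), $f$ is positive on $\Pi(u)+\beta^{-n}U$ for every $u\in\set{0,1}^n$. For each $n$ the intervals $\Pi(u)+\beta^{-n}I$ cover $I$. Hence each interval $J\subset I$ contains one of them, for a suitable $n$, of length at least $|J|/(2\beta)$. So $J$ contains an interval of length at least $|U||J|/(2\beta b)$ which misses $Z$. This means that $Z$ is porous, and therefore $\alpha<1$.

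Next we estimate the topological entropy of $\Sigma$. By Lemma \ref{lem:branching} (i) the set $Z\cap B$ is nonempty, and $Z\cap(0,b)$ is covered by countably many similar copies of it. So $\dim_H(Z\cap B)=\alpha$. Then for any $\ep>0$ and all large $n$, the set $Z\cap B$ contains at least $\beta^{(\alpha-\ep)n}$ points whose mutual distances exceed $b\beta^{-n}$. Expansions of two such points cannot have a common prefix of length $n$. By Lemma \ref{lem:branching} (ii) it follows that
\[
h_{\rm top}(\Sigma)\ge\alpha\log\beta+\frac{\log2}{n_1}.
\]

By the variational principle, $\Sigma$ carries an ergodic measure $\nu$ with $h(\nu)>\alpha\log\beta$. Since $\alpha<1$, Lemma \ref{lem:JR} shows that the image of $\nu$ has dimension larger than $\alpha$. But this image is carried by $Z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Theorem \ref{th:density} (i) and (iii) we have $f\ge f_0$ on $B$ for some $f_0>0$. Let $C$ be the constant in Theorem \ref{th:density} (ii), and put $C_1:=3C/f_0$. Then for all large $N$, every interval $J\subset B$ of length $C_1\beta^{-(1+\ga)N}$ satisfies
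\[
\mu_N(J)\ge\frac{f_0}2|J|-C\beta^{-(1+\ga)N}>0.
\]
The atoms of $\mu_N$, multiplied by $\beta^N$, form the set
\[
X_{\beta,N}:=\set{\sum_{i=0}^{N-1}d_i\beta^i:d_i\in\set{0,1}}\subset X_\beta.
\]
Therefore, for all large $N$,
\begin{equation}\label{eq:dense}
\textrm{every subinterval of $\beta^NB$ of length $C_1\beta^{-\ga N}$ meets $X_{\beta,N}$.}
\end{equation}

First we prove (i). For large $j$ choose $N$ with $\beta^{N-1}\le x_j<\beta^N$. Since $[1/\beta,1]$ lies in the interior of $B$, by (\ref{eq:dense}) it follows that
\[
x_{j+1}-x_j\le C_1\beta^{-\ga N}\le C_1x_j^{-\ga}.
\]
The finitely many remaining $j$ are covered by enlarging the constant.

Next we prove (ii). Given $\ep>0$, fix $N$ such that (\ref{eq:dense}) holds and $C_1\beta^{-\ga N}<\ep$. If $\beta'$ is sufficiently close to $\beta$, then each point of $\beta^NB$ lies within $2\ep$ of $X_{\beta',N}$, and $|\beta^NB|>(\beta')^N$. Note that
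\[
X_{\beta'}=X_{\beta',N}+(\beta')^NX_{\beta'},
\]
and that all gaps of $X_{\beta'}$ are at most $1$. So the translates of $\beta^NB$ by the elements of $(\beta')^NX_{\beta'}$ cover a half line, and each point of this half line lies within $2\ep$ of $X_{\beta'}$. Hence $L(\beta')\le4\ep$, proving (ii).

Finally, by (i) the set $\set{\beta\in(1,\beta_G):L(\beta)>0}$ is contained in $\mathcal E$, so it has Hausdorff dimension zero. By (ii), for each $n\in\N$ the closure in $(1,\beta_G)$ of $\set{\beta:L(\beta)\ge1/n}$ is also contained in $\mathcal E$, and thus it is nowhere dense. Taking the union over $n$ shows that the set is meagre.
\end{proof}

\end{document}
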